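\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Decay and soliton resolution for KdV]{Local decay and soliton resolution without weights in KdV type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every solution of the Korteweg-de Vries equation with data in $L^2$ or $H^1$ tends to zero, in that norm, in any region $|x|\le o(t)$. This region is optimal, and no smallness or integrability is assumed. More generally, every such solution resolves into solitons, possibly infinitely many, and a radiation that spreads to the left. For small solutions of possibly non-integrable perturbations of KdV, we show that $u$ tends to zero uniformly, and $\partial_xu$ in $L^2$, in the same regions. This proves the conjecture of Mu\~noz and Ponce on decay in compact sets.
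\end{abstract}

\maketitle

\section{Introduction and main results}

We study real-valued solutions of the generalized Korteweg-de Vries equation
\be\label{gKdV}
\partial_tu+\partial_x(\partial_x^2u+f(u))=0,\qquad (t,x)\in\R\times\R,
\ee
with a nonlinearity that is quadratic at the origin:
\be\label{f}
f\in C^2(\R),\qquad f(s)=s^2+o(s^2)\quad\text{as } s\to0.
\ee
This class contains KdV ($f(s)=s^2$), the Gardner equation (a cubic term is added), and many non-integrable models. The mass $\int u^2dx$ and the energy $\int e\,dx$ are conserved, where
\[
e:=\tfrac12(\partial_xu)^2-F(u),\qquad F(s):=\int_0^sf.
\]
KdV is globally well-posed in $H^1$ \cite{KPV} and in $L^2$ \cite{Bo}. Its solitons are $Q_c(x-ct)$, with $c>0$ and $Q_c(x)=\frac{3c}2\sech^2(\sqrt c\,x/2)$.

\medskip

Mu\~noz and Ponce \cite[Theorems 1.5 and 1.6]{MP} proved that a solution of \eqref{gKdV} which is small in $H^1$ and bounded in $L^1$, uniformly in time, tends to zero in $H^1(|x|<Ct^{1/2}/\log t)$. They conjectured that the $L^1$ bound is not needed for decay on compact sets. M\'endez, Mu\~noz, Poblete and Pozo \cite{MMPP} removed that bound and reached the region $|x|<t^b$, $b<2/3$, but only along a sequence of times. The full limit is listed as an open problem, even for small data, in the survey \cite{Mu}.

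For KdV data with enough spatial decay, inverse scattering gives precise asymptotics \cite{ES,DVZ,GT}; see also \cite{IKT}. There are results as well for special long-range data \cite{Ry} and for integrable reflectionless data \cite{Ec}. We know of none that covers general data in $H^1$. For recent work on soliton resolution for the Benjamin-Ono equation, see \cite{GGM,PT}.

\medskip

Throughout the paper, $\la$ is any function such that
\be\label{la}
\la(t)\ge1,\qquad \lim_{t\to+\infty}\frac{\la(t)}t=0,\qquad\text{and}\qquad I(t):=(-\la(t),\la(t)).
\ee
We only consider $t\to+\infty$. Negative times follow from the symmetry $u\mapsto u(-t,-x)$.

\begin{thm}[Local decay for KdV]\label{T1}
Let $f(s)=s^2$, $\sigma\in\{0,1\}$, and let $u$ be the solution with data $u_0\in H^\sigma(\R)$. Then
\be\label{decay}
\lim_{t\to+\infty}\|u(t)\|_{H^\sigma(I(t))}=0.
\ee
\end{thm}

\begin{rem}
The region is optimal. For every $\delta>0$, a soliton of speed $c<\delta$ stays in $|x|<\delta t$.
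\end{rem}

Theorem \ref{T1} is part of a description of the solution on the whole line. Let
\[
E_j=-\ka_j^2,\qquad \ka_1>\ka_2>\dots>0,
\]
be the negative eigenvalues of $-\partial_x^2-u_0/3$. Let $N\in\{0,1,\dots,\infty\}$ be their number, and put $c_j:=4\ka_j^2$.

\begin{thm}[Soliton resolution for KdV]\label{T2}
Under the hypotheses of Theorem \ref{T1}, there are positions
\be\label{xj}
x_j(t)=c_jt+\frac2{3c_j}\int_0^{c_jt}u_0(x)\,dx+O_j(t^{1/3}),
\ee
integers $N(t)\nearrow N$, and a finite measure $\mu$ on $(-\infty,0)$ without atoms, such that
\[
r(t):=u(t)-\sum_{j\le N(t)}Q_{c_j}(\cdot-x_j(t))
\]
satisfies, for every bounded continuous function $\chi$,
\be\label{velr}
\lim_{t\to+\infty}\int\chi(x/t)\,r^2(t,x)\,dx=\int\chi\,d\mu.
\ee
Moreover,
\be\label{rdecay}
\lim_{t\to+\infty}\Big(\|r(t)\|_{H^\sigma(x>-\la(t))}+\sup_{y\in\R}\|r(t)\|_{H^\sigma(y+I(t))}\Big)=0.
\ee
In particular, $\|r(t)\|_{L^\infty(\R)}\to0$ if $u_0\in H^1(\R)$.
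\end{thm}

\begin{rem}
The measure $\mu$ is determined by the trace formula for $u_0$; see Lemma \ref{trace} and Proposition \ref{vel}. We do not claim that $r$ approaches a solution of the Airy equation. By \eqref{xj}, $x_j(t)-c_jt$ need not be bounded.
\end{rem}

We now turn to general $f$. A \emph{strong solution} is a solution $u\in C(\R:H^1(\R))$ with $\partial_xf(u)\in L^1_{loc}(\R:H^1(\R))$, like those constructed in \cite{KPV}.

\begin{thm}[Perturbations of KdV]\label{T3}
Assume \eqref{f}. There is $\ve=\ve(f)>0$, with $\ve=+\infty$ if $f(s)=s^2$, such that every strong solution $u\in L^\infty(\R:H^1(\R))$ with $\sup_t\|u(t)\|_{L^\infty}<\ve$ satisfies
\be\label{pert}
\lim_{t\to+\infty}\Big(\|u(t)\|_{L^\infty(I(t))}+\|\partial_xu(t)\|_{L^2(I(t))}\Big)=0.
\ee
Consequently:
\begin{enumerate}
\item[(i)] $u(t)\to0$ in $H^1(-R,R)$ for every $R>0$;
\item[(ii)] if $u\in L^\infty(\R:L^p(\R))$ for some $p\in[1,2)$, then $\|u(t)\|_{H^1(I(t))}\to0$.
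\end{enumerate}
\end{thm}

\begin{rem}
Part (i) is the conjecture of \cite{MP}. Part (ii), with $p=1$, extends the decay statements of \cite{MP} from $t^{1/2}/\log t$ to $o(t)$. One question is left open: for $f(s)\ne s^2$, we do not know whether $\|u(t)\|_{L^2(I(t))}\to0$ without the extra hypothesis in (ii).
\end{rem}

The main step for Theorems \ref{T1} and \ref{T2} is that all weak limits of translates of $u(t)$ are reflectionless potentials. For translates of a fixed potential this is a theorem of Remling \cite{Re}, based on \cite{BP}. Kotani \cite{Ko} obtained a version for the KdV flow with special data, and the question for general flows is raised in \cite{Re2}. Our proof takes weak limits in a Hardy space, in the spirit of Szeg\H o theory (cf. \cite{PY}). It uses a WKB phase as in \cite{CK}, and the Szeg\H o condition of \cite{DK,KS}. We then follow the mass with the conservation laws of the Gardner transform \cite{MGK}. Their use for rough solutions and for equicontinuity follows Killip and Vi\c san \cite{KV}.

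Theorem \ref{T3} does not use integrability. It rests on the fact that, although the equation is focusing, the energy flux has a sign up to an exact derivative (Lemma \ref{sign}). Weighted energy identities go back to Kato \cite{Ka} and are used in \cite{MM,MP}. Tao \cite{Ta} exploited the energy flux in the defocusing case.

Section \ref{S2} collects the spectral tools. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S3}. Section \ref{S4}, which is independent of the other two, contains the proof of Theorem \ref{T3}.

\section{Weyl solutions and the KdV flow}\label{S2}

Primes denote $x$-derivatives. Let $q$ be real with $\|q\|_{L^2}\le M$, and let $H=-\partial_x^2+q$. Its spectrum consists of $[0,\infty)$ and simple eigenvalues $E_j=-\ka_j^2$, with real normalized eigenfunctions $\varphi_j$. Fix $\ka_0=\ka_0(M)$ such that $H\ge-\ka_0^2$, and set
\[
\mathcal D:=\C\setminus[-\ka_0^2,\infty),\qquad d(z):=\dist(z,\partial\mathcal D)\ge|\im z|.
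\]
We always write $z=-\ka^2$ with $\re\ka>0$. Constants may depend on $M$ and on a bounded set in which $z$ varies.

For $z\in\mathcal D$, the solutions $\psi_\pm$ of $H\psi=z\psi$ that are square integrable at $\pm\infty$ are unique up to a factor and have no zeros. Put
\[
w_\pm:=\mp\psi_\pm'/\psi_\pm-\ka,\qquad g:=(2\ka+w_++w_-)^{-1},
\]
so that
\be\label{ric}
\mp w_\pm'+2\ka w_\pm+w_\pm^2=q.
\ee
The function $g(x;z)$ is the diagonal of the kernel of $(H-z)^{-1}$. It is a Herglotz function of $z$, with singular part $\varphi_j(x)^2/(E_j-z)$ at $E_j$, and $2\ka g\to1$ as $\ka\to+\infty$. Since $\delta_x\in H^{-1}$,
\be\label{gb}
|g(x;z)|\le C/\dist(z,\operatorname{spec}H).
\ee
Writing $g=\psi_+\psi_-$ with Wronskian one gives
\be\label{gid}
2gg''-(g')^2-4(q-z)g^2=-1.
\ee

\begin{lem}\label{weyl}
For $z\in\mathcal D$ bounded, $\|w_\pm\|_{L^2}+\|w_\pm\|_{L^\infty}\le Cd(z)^{-2}$. If $q_n\rightharpoonup q$ weakly in $L^2$, the corresponding $w_\pm$ and $g$ converge pointwise. If $q_n\to q$ strongly, the $w_\pm$ also converge in $L^2$.
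\end{lem}

\begin{proof}
Fix $x$ and let $\Psi(y)=\psi_+(y)/\psi_+(x)$ for $y>x$. If $H^D$ is the Dirichlet operator on $(x,\infty)$ and $\chi(y)=e^{x-y}$, then $\Psi=\chi-(H^D-z)^{-1}(H-z)\chi$. Hence $\|\Psi\|_{H^2}\le C/d(z)$. Integrating $(e^{-\ka y}(\Psi'+\ka\Psi))'=e^{-\ka y}q\Psi$, we get
\[
|w_+(x)|\le\frac C{d(z)}\int_x^\infty e^{-(y-x)\re\ka}|q(y)|\,dy.
\]
Since $\re\ka\ge c\,d(z)$, Young's inequality gives the bounds. If $q_n\rightharpoonup q$, every weak $H^2$ limit of the $\Psi_n$ solves $H\Psi=z\Psi$ with $\Psi(x)=1$. So $\Psi_n'(x)\to\Psi'(x)$. Convergence in $L^2$ follows from the last display by dominated convergence. The case of $w_-$ is symmetric.
\end{proof}

For large real $\ka$, put $\ve=1/(2\ka)$ and $W=2\ka w_-$. Then \eqref{ric} reads
\be\label{gard}
q=W+\ve W'+\ve^2W^2.
\ee
The operator $(1+\ve\partial_x)^{-1}$ has norm $1$ on $L^2$, and norm at most $\ve^{-1/2}$ from $L^2$ to $L^\infty$. Solving \eqref{gard} by contraction therefore gives
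\be\label{Wb}
\|W\|_{L^2}\le2M,\quad \|W\|_{L^\infty}\le2M\ve^{-1/2},\quad W=(1+\ve\partial_x)^{-1}q+O_{L^2}(\ve^{3/2}).
\ee

The next lemma is the Zakharov-Faddeev trace formula \cite{ZF}. The point for us is the absence of atoms.

\begin{lem}\label{trace}
There is a positive measure $\rho$ on $\R$, of total mass $\frac14\|q\|_{L^2}^2$ and without atoms, such that
\be\label{A}
\mathcal A(z;q):=\int w_-^2\,dx=\int\frac{d\rho(E)}{E-z},\qquad z\in\mathcal D.
\ee
On $(-\infty,0)$ one has $d\rho=2|E|^{1/2}\,\#\{j:E_j<E\}\,dE$. In particular, $\sum_j\ka_j^3<\infty$.
\end{lem}

\begin{proof}
Let $q$ be a Schwartz function, and let $a(k)$ be the inverse of the transmission coefficient. For large $\ka$, the classical dispersion relation \cite{ZF} is
\[
\log a(i\ka)=\sum_j\log\frac{\ka-\ka_j}{\ka+\ka_j}+\frac\ka\pi\int_\R\frac{\log|a(k)|}{k^2+\ka^2}\,dk,\qquad |a(k)|\ge1.
\]
By \eqref{ric}, also $\log a(i\ka)=\int w_-=\frac1{2\ka}(\int q-\mathcal A)$. The terms of order $1/\ka$ give $\int q=-4\sum\ka_j+\frac2\pi\int\log|a|$. Hence
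\[
\mathcal A=4\sum_j\int_0^{\ka_j}\frac{s^2\,ds}{\ka^2-s^2}+\frac2\pi\int_\R\frac{k^2\log|a(k)|}{k^2+\ka^2}\,dk,
\]
which is \eqref{A}. The total mass is $\lim_{\ka\to\infty}\ka^2\mathcal A=\frac14\|q\|_{L^2}^2$, by \eqref{Wb}.

For general $q$, approximate in $L^2$. The functions $\mathcal A$ converge by Lemma \ref{weyl}, so the measures converge vaguely. The negative eigenvalues converge too. The total mass is computed as before.

It remains to exclude an atom at $E_0\ge0$. Let $v=q\mathbf 1_{|x|<R}$. The variation formula $\delta\log a=\int g\,\delta q$ and approximation give
\[
\mathcal A(z;q)-\mathcal A(z;q-v)=\int_0^1\!\!\int v(x)\big(1-2\ka\,g(x;z;q-sv)\big)\,dx\,ds.
\]
Take $z=E_0+iy$ and let $y\downarrow0$. Since $g$ is Herglotz, $yg$ has a purely imaginary limit, and it is bounded by \eqref{gb}. Also $\ka\to-i\sqrt{E_0}$. Thus $y\im(\ka g)\to0$ boundedly. As $\rho(\{E_0\})=\lim y\im\mathcal A$, the potentials $q$ and $q-v$ have the same atom at $E_0$. So this atom is at most $\frac14\|q\|^2_{L^2(|x|>R)}$, for every $R$.
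\end{proof}

We shall use a simple case of Levinson's log-log theorem. Given $J=[\alpha_1,\alpha_2]$, let $\Delta$ be an open isosceles triangle in the upper half-plane, with base $J$ and base angles at most $\pi/18$. The function
\be\label{Gamma}
\Gamma(z):=\exp\big(-(z-\alpha_1)^{-6}-(z-\alpha_2)^{-6}\big)
\ee
satisfies $|\Gamma|\le1$ on $\overline\Delta$, and $|\Gamma|\le\exp(-c|\im z|^{-6})$ on the two slanted sides. Applying the maximum principle to $\Gamma h$, in the rhombus formed by $\Delta$ and its reflection, we obtain the following.

\begin{lem}\label{lev}
A family of analytic functions $h$ on an open set, all satisfying the bound $|h(z)|\le\exp(C|\im z|^{-4})$, is locally bounded.
\end{lem}

From now until the end of Section \ref{S3}, $u$ is an $L^2$ solution of KdV and $q:=-u/3$, so that
\[
\partial_tq=-q'''+6qq'.
\]
By \cite{Bo}, $q$ is a limit of Schwartz solutions in $C([-T,T]:L^2)$, for every $T$. For Schwartz solutions, the Jost solutions
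\be\label{jost}
\exp\Big(\mp(\ka x-4\ka^3t)\pm\int_x^{\pm\infty}w_\pm\Big)
\ee
solve the Lax system
\be\label{lax}
H(t)\psi=z\psi,\qquad \partial_t\psi=(2q+4z)\psi'-q'\psi.
\ee
Hence $w:=w_-$ solves $\partial_tw=(-w''+6\ka w^2+2w^3)'$. Multiplying by $2w$ and using \eqref{ric}, we find
\be\label{cons}
\partial_tw^2=(3q^2+12zw^2-4\ka w^3)'-(6\ka w^2+2w^3)''-(w^2)'''.
\ee
By Lemma \ref{weyl}, \eqref{cons} holds for $L^2$ solutions, when tested against smooth functions of $x$ that are bounded together with their derivatives. In particular $\mathcal A$, $\rho$ and the $E_j$ do not depend on $t$.

\begin{lem}\label{equi}
If $u_0\in H^\sigma$ with $\sigma\in\{0,1\}$, then $\sup_t\|q(t)-W(t)\|_{H^\sigma}\to0$ as $\ve\to0$. For fixed $\ve$, $W(t)$ is bounded in $H^{\sigma+1}$.
\end{lem}

\begin{proof}
By \eqref{gard} and \eqref{Wb},
\[
\|q\|_{L^2}^2-\|W\|_{L^2}^2=\ve^2\|W'\|_{L^2}^2+O(\ve^{3/2}).
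\]
The left side is conserved, and $\ve W'(0)\to0$ in $L^2$ by \eqref{gard} and \eqref{Wb}. So $\ve W'(t)\to0$ uniformly in $t$, which proves the case $\sigma=0$.

If $\sigma=1$, then $q$ is bounded in $H^1$. So is $W=(1+\ve\partial_x)^{-1}(q-\ve^2W^2)$, uniformly in small $\ve$. From \eqref{gard} we get $\ve^{-2}\int(q^2-W^2)=\int(W'^2+2W^3+\ve^2W^4)$, and then
\[
\int(q'^2+2q^3)-\ve^{-2}\int(q^2-W^2)=\ve^2\|W''\|_{L^2}^2+O(\ve).
\]
Again the left side is conserved, and $\ve W''(0)\to0$ in $L^2$. We conclude by \eqref{gard}.
\end{proof}

Next, for a Schwartz solution let $P(t,x):=\int_{-\infty}^xq(t)-\int_{-\infty}^0q(0)$. Then $P'=q$, $\partial_tP=-q''+3q^2$ and $P(0,x)=\int_0^xq(0)$. Averaging $P$ in $x$ against a bump function of width $R\ge1$ changes it by $O(R^{1/2})$, and the average has time derivative $O(R^{-1})$. The choice $R=1$ shows that $P$ extends by continuity to $L^2$ solutions. The choice $R=t^{2/3}$ gives the second of the bounds
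\be\label{P}
|P(t,x)-P(t,y)|\le M|x-y|^{1/2},\qquad |P(t,x)-P(0,x)|\le Ct^{1/3}\quad(t\ge1).
\ee
Define
\[
\theta(t,x;z):=\ka x-4\ka^3t+\frac{P(t,x)}{2\ka},\qquad m_\pm(z):=-\ka-w_\pm(0,0;z).
\]
The $m_\pm$ are the Weyl functions of $q(0)$ on the two half-lines, and they are Herglotz. By the quasi-Szeg\H o condition of Killip and Simon \cite[Theorem 1.2]{KS}, which holds for every $L^2$ potential,
\be\label{szego}
\log\im m_\pm(E+i0)\in L^1_{loc}(0,\infty).
\ee

\begin{lem}\label{main}
For each $(t,x)$ there are functions $\mathsf C,\mathsf S$, analytic in $z\in\C\setminus\{0\}$ and real for real $z$, with the following property. Put $\psi_\pm:=\mathsf C\pm m_\pm\mathsf S$ and $h_\pm:=e^{\pm\theta}\psi_\pm$. Then, for nonreal $z$,
\be\label{gh}
g(t,x;z)=-\frac{\psi_+\psi_-}{m_++m_-}=-\frac{h_+h_-}{m_++m_-},\qquad |h_\pm|\le\exp(C|\im z|^{-4}).
\ee
The constant $C$ is independent of $(t,x)$, and uniform for $z$ in compact subsets of $\C\setminus\{0\}$.
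\end{lem}

\begin{proof}
For a Schwartz solution, let $\mathsf C,\mathsf S$ solve \eqref{lax} with $\mathsf C=\mathsf S'=1$ and $\mathsf C'=\mathsf S=0$ at $(t,x)=(0,0)$. They are entire in $z$, real for real $z$, and have Wronskian one. The functions $\psi_\pm$ are the Jost solutions \eqref{jost} divided by their values at $(0,0)$. This gives the formula for $g$.

Insert $2\ka w_\pm=q\pm w_\pm'-w_\pm^2$ in \eqref{jost}, and recall that $\int q$ is conserved. We obtain
\[
h_\pm(t,x)=\exp\frac{\gamma_\pm(0,0)-\gamma_\pm(t,x)}{2\ka},\qquad \gamma_\pm:=w_\pm\pm\int_x^{\pm\infty}w_\pm^2.
\]
The bound now follows from Lemma \ref{weyl}.

For an $L^2$ solution, fix $(t,x)$ and approximate. For nonreal $z$, the quantities $\theta$, $h_\pm$, $m_\pm$ and $g$ converge. Hence so do
\[
\mathsf S=-g(0,0;z)(\psi_+-\psi_-)\qquad\text{and}\qquad\mathsf C=\psi_+-m_+\mathsf S,
\]
and these are bounded by $\exp(C_{t,x}|\im z|^{-4})$. By Lemma \ref{lev} and Vitali's theorem, they converge locally uniformly in $\C\setminus\{0\}$.
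\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S3}

\noindent\underline{Step 1:} Position of the bound states.
\medskip

The functions $\varphi_j(0,\cdot)$ have countably many zeros in all. After a translation, which does not affect the statements, we may assume that $\varphi_j(0,0)\ne0$ for every $j$. Let $x_j(t)$ be a point where $|\varphi_j(t,\cdot)|$ is maximal.

\begin{lem}\label{eig}
Formula \eqref{xj} holds. Moreover, for $t\ge1$,
\be\label{loc}
|\varphi_j(t,x_j(t))|\ge\ka_j^2/M,\qquad |\varphi_j(t,x)|\le C_je^{-\ka_j|x-x_j(t)|/2}.
\ee
\end{lem}

\begin{proof}
The lower bound follows from $\ka_j^2\le-\int q\varphi_j^2\le M\|\varphi_j\|_{L^\infty}$.

Since $\varphi_j(0,0)\neq0$, the functions $m_\pm$ are analytic near $E_j$, and $m_+(E_j)=-m_-(E_j)$. Thus $\psi_+=\psi_-$ at $z=E_j$. Taking residues in $g(t,x;z)=\psi_+\psi_-\,g(0,0;z)$, we get
\[
\varphi_j(t,x)^2=\psi_\pm(t,x;E_j)^2\,\varphi_j(0,0)^2
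\]
for both signs. By \eqref{gh} and Lemma \ref{lev}, $h_\pm(t,x;E_j)$ is bounded in $(t,x)$. Therefore
\[
|\varphi_j(t,x)|\le C_je^{-|\theta_j(t,x)|},\qquad \theta_j(t,x):=\ka_j(x-c_jt)+\frac{P(t,x)}{2\ka_j}.
\]
It follows that $\theta_j(t,x_j(t))$ is bounded. The first estimate in \eqref{P} then gives the upper bound in \eqref{loc}. Using \eqref{P} again, $x_j(t)-c_jt=O(t^{1/2})$, and hence $P(t,x_j(t))=P(0,c_jt)+O(t^{1/3})$. This yields \eqref{xj}.
\end{proof}

\medskip
\noindent\underline{Step 2:} Weak limits of the solution.
\medskip

\begin{prop}\label{refl}
Let $t_n\to+\infty$, $y_n\in\R$, and suppose that $q(t_n,y_n+\cdot)\rightharpoonup\tilde q$ in $L^2$. Let $\tilde g$ be the diagonal Green function of $\tilde q$. Then, for every $x$,
\[
\re\tilde g(x;E+i0)=0\qquad\text{for a.e. }E>0.
\]
\end{prop}

\begin{proof}
Changing $y_n$, we may take $x=0$. Passing to a subsequence, $y_n/t_n\to v\in[-\infty,\infty]$. It suffices to prove the claim on a compact interval $J\subset(0,\infty)$ with $-v/12\notin J$. An index $n$ will denote evaluation at $(t_n,y_n)$.

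By \eqref{gh} and Montel's theorem, we may assume that $h_{\pm,n}\to\tilde h_\pm$ in the upper half-plane. By Lemma \ref{weyl}, $\tilde g=-\tilde h_+\tilde h_-/(m_++m_-)$.

\smallskip
\emph{The phase.} With $k=i\ka$, so that $z=k^2$, we have
\[
\re\theta_n=\im k\,\Big(y_n+12t_n(\re k)^2-4t_n(\im k)^2+\frac{P(t_n,y_n)}{2|k|^2}\Big).
\]
By \eqref{P}, $P(t_n,y_n)=o(t_n+|y_n|)$. Choose the triangle $\Delta$ over $J$ thin enough. Then the bracket tends either to $+\infty$ or to $-\infty$, uniformly on $\overline\Delta$. We treat the first case; in the second, exchange the signs $\pm$. Thus, for large $n$,
\be\label{phase}
|e^{-2\theta_n}|\le1\ \text{ on }\overline\Delta,\qquad e^{-2\theta_n}\to0\ \text{ in }\Delta.
\ee

\emph{Two identities on $J$.} At a.e. point of $J$, the functions $m_\pm$ have finite boundary values with positive imaginary parts, by \eqref{szego}. On $J$, $\mathsf C$ and $\mathsf S$ are real and $\theta$ is imaginary. From
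\[
\overline{\psi_+}=\psi_+-2i(\im m_+)\mathsf S\qquad\text{and}\qquad \mathsf S=\frac{\psi_+-\psi_-}{m_++m_-}
\]
we obtain
\be\label{jump}
\overline{h_{+,n}}=(1-B)\,e^{-2\theta_n}h_{+,n}+B\,h_{-,n},\qquad B:=\frac{2i\im m_+}{m_++m_-}.
\ee
Note that $B$ does not depend on $n$, and $|B|\le2$. Expanding \eqref{gh} in terms of $\mathsf C$ and $\mathsf S$ also gives
\be\label{img}
\im g_n=\frac{\im m_-\,|h_{+,n}|^2+\im m_+\,|h_{-,n}|^2}{|m_++m_-|^2}.
\ee
Since $g_n$ is Herglotz, $\int_J\im g_n\,dE\le C\im g_n(i)\le C$.

\smallskip
\emph{A uniform Hardy space bound.} By \eqref{szego}, there is an outer function $O$ on the upper half-plane with $|O|^2=\min(1,\im m_+,\im m_-)$ on $J$, and $|O|=1$ on $\R\setminus J$. With $\Gamma$ as in \eqref{Gamma}, set
\[
\Omega:=\frac{\Gamma\,O}{(m_++i)(m_-+i)}.
\]
Then $|\Omega|\le1$ in $\Delta$, and $\Omega\neq0$ a.e. on $J$. The functions $\Omega h_{\pm,n}$ have three properties.
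\begin{itemize}
\item Each is bounded in $\Delta$, because $\mathsf C$ and $\mathsf S$ are analytic across $J$.
\item They are bounded uniformly in $n$ on the slanted sides, by \eqref{gh} and the decay of $\Gamma$.
\item On $J$ they satisfy $|\Omega h_{\pm,n}|^2\le4\im g_n$. This follows from \eqref{img} and the inequality $|m_++m_-|\le2|m_++i||m_-+i|$.
\end{itemize}
Hence they are bounded in the Hardy-Smirnov space $E^2(\Delta)$. By \eqref{phase}, so is $\Omega e^{-2\theta_n}h_{+,n}$.

\smallskip
\emph{Passing to the limit.} Through boundary values, $E^2(\Delta)$ is a closed subspace of $L^2(\partial\Delta)$ on which evaluations at interior points are continuous \cite[Chapter 10]{Du}. So a bounded sequence that converges pointwise in $\Delta$ converges weakly on the boundary. Thus, in $L^2(J)$,
\[
\Omega h_{\pm,n}\rightharpoonup\Omega\tilde h_\pm,\qquad \Omega e^{-2\theta_n}h_{+,n}\rightharpoonup0.
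\]
Multiply \eqref{jump} by $|\Omega|^2$ and take weak limits. We get $\overline{\tilde h_+}=B\tilde h_-$ a.e. on $J$, for the nontangential boundary values. Therefore $\tilde g=i|\tilde h_+|^2/(2\im m_+)$ a.e. on $J$.
\end{proof}

Let $q_j:=-Q_{c_j}/3=-2\ka_j^2\sech^2(\ka_jx)$.

\begin{prop}\label{prof}
The following hold weakly in $L^2$.
\begin{enumerate}
\item[(a)] If $t_n\to+\infty$ and $|y_n-x_j(t_n)|\to\infty$ for every $j$, then $q(t_n,y_n+\cdot)\rightharpoonup0$.
\item[(b)] $q(t,x_j(t)+\cdot)\rightharpoonup q_j$ as $t\to+\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tilde q$ be a weak limit along a subsequence; in case (b), put $y_n=x_j(t_n)$. By \eqref{gb} and Vitali's theorem, $g(t_n,y_n+x;\cdot)\to\tilde g(x;\cdot)$ off the fixed set $\operatorname{spec}H$. The singular part of $\tilde g$ at $E_l$ is $\lim_n\varphi_l(t_n,y_n+x)^2/(E_l-z)$. By Lemma \ref{eig}, $\tilde g$ has no pole on $(-\infty,0)$ in case (a), and at most the pole $E_j$ in case (b).

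A Herglotz function is determined, up to a positive factor, by the boundary values of its argument. By Proposition \ref{refl}, $\arg\tilde g=\pi/2$ a.e. on $(0,\infty)$. On $(-\infty,0)$, $\tilde g$ is real, increasing away from its pole, and positive near $-\infty$. So it is negative only on an interval $(E_j,E_j+\beta(x))$, with $\beta(x)\ge0$. Since $2\ka\tilde g\to1$ as $\ka\to\infty$, it follows that
\[
\tilde g=\frac1{2\ka}\quad\text{in case (a)},\qquad \tilde g=\frac1{2\ka}\Big(1+\frac{\beta(x)}{E_j-z}\Big)\quad\text{in case (b)}.
\]
In case (a), \eqref{gid} gives $\tilde q=0$. In case (b), put $\zeta=E_j-z$. Then \eqref{gid} becomes
\[
2(\zeta+\beta)\beta''-\beta'^2-4(\tilde q+\ka_j^2+\zeta)(\zeta+\beta)^2=-4(\zeta+\ka_j^2)\zeta^2.
\]
Comparing powers of $\zeta$, we find
\[
\tilde q=-2\beta,\qquad \beta''=4\ka_j^2\beta-6\beta^2,\qquad \beta'^2=4\beta^2(\ka_j^2-\beta).
\]
Also $\beta(x)=2\ka_j\lim_n\varphi_j(t_n,y_n+x)^2$ has a positive maximum at $x=0$, by the choice of $x_j$ and \eqref{loc}. Hence $\beta=\ka_j^2\sech^2(\ka_jx)$.
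\end{proof}

\medskip
\noindent\underline{Step 3:} Asymptotic velocity of the mass.
\medskip

Let $\mu$ be the image of the measure $36\rho|_{(0,\infty)}$ under $E\mapsto-12E$. It has no atoms, by Lemma \ref{trace}.

\begin{prop}\label{vel}
For every bounded continuous $\chi$,
\be\label{velu}
\lim_{t\to+\infty}\int\chi(x/t)\,u^2(t,x)\,dx=\int\chi\,d\mu+\sum_j\chi(c_j)\|Q_{c_j}\|_{L^2}^2.
\ee
\end{prop}

\begin{proof}
Fix $z$ with $\im z>0$. Let $w=w_-$, and let $w_j$ be the corresponding function for $q_j$. By Proposition \ref{prof} and Lemma \ref{weyl}, $w(t,x_j(t)+\cdot)\to w_j$ pointwise and boundedly, and
\[
\lim_{R\to\infty}\limsup_{t\to+\infty}\ \sup\big\{|w(t,x)|:\ |x-x_j(t)|>R\ \text{ for all }j\le R\big\}=0.
\]
Recall that $w(t)$ is bounded in $L^2\cap L^\infty$ and that $x_j(t)/t\to c_j$. Hence $\sum_j\|w_j\|_{L^2}^2<\infty$ by Fatou's lemma, and for each $s>0$
\be\label{cubic}
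\lim_{T\to\infty}\int e^{ix/T}w^3(sT,x)\,dx=\sum_je^{ic_js}\int w_j^3.
\ee
For $s\ge0$ and $T\ge1$, define
\begin{align*}
U_T(s)&:=\int e^{ix/T}q^2(sT,x)\,dx-\sum_je^{ic_js}\int q_j^2,\\
V_T(s)&:=\int e^{ix/T}w^2(sT,x)\,dx-\sum_je^{ic_js}\int w_j^2.
\end{align*}
Applied to a soliton, \eqref{cons} gives $-c_j\int w_j^2=\int(3q_j^2+12zw_j^2-4\ka w_j^3)$. Now test \eqref{cons} against $e^{ix/T}$ and use \eqref{cubic}. We obtain
\[
\frac{d}{ds}V_T=-12izV_T-3iU_T+\eta_T,
\]
where $\eta_T$ is uniformly bounded and $\eta_T(s)\to0$ for each $s>0$. Multiplying by $e^{12izs}$ and integrating,
\be\label{lap}
\lim_{T\to\infty}3i\int_0^\infty e^{12izs}U_T(s)\,ds=\lim_{T\to\infty}V_T(0)=\int_{(0,\infty)}\frac{d\rho(E)}{E-z}.
\ee
The last equality comes from Lemma \ref{trace}, applied to $q(0)$ and to each $q_j$. Indeed, $q_j$ is reflectionless with the single eigenvalue $E_j$, so the terms $\int w_j^2$ account exactly for $\rho|_{(-\infty,0)}$.

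The functions $U_T$ are uniformly bounded. They are also equicontinuous. To see this, note that by Lemma \ref{equi} we may replace $q^2$ by $W^2$ with a uniformly small error, and that $\int e^{ix/T}W^2(sT,x)\,dx$ is Lipschitz in $s$, uniformly in $T$, by \eqref{cons}. By \eqref{lap} and uniqueness of the Laplace transform, every locally uniform limit of $U_T$ equals $4\int_{(0,\infty)}e^{-12iEs}d\rho(E)$. So $U_T$ converges to this function.

Taking $T=t/s$ and recalling that $u^2=9q^2$, we get \eqref{velu} for $\chi(y)=e^{isy}$, $s\ge0$. L\'evy's continuity theorem finishes the proof.
\end{proof}

\medskip
\noindent\underline{Step 4:} End of the proof.
\medskip

The limit measure in \eqref{velu} has no atom at $0$. This gives \eqref{decay} for $\sigma=0$.

For a finite $n\le N$, let $r_n:=u-\sum_{j\le n}Q_{c_j}(\cdot-x_j(t))$. Expand the square, and use \eqref{velu} and Proposition \ref{prof}(b). We get
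\[
\lim_{t\to+\infty}\int\chi(x/t)\,r_n^2\,dx=\int\chi\,d\mu+\sum_{j>n}\chi(c_j)\|Q_{c_j}\|_{L^2}^2.
\]
Weak convergence of finite measures is metrizable, so \eqref{velr} holds if $N(t)$ increases to $N$ slowly enough. Since $\mu$ has no atoms, the distribution functions in \eqref{velr} converge uniformly. As $\mu([0,\infty))=0$, this gives \eqref{rdecay} for $\sigma=0$.

Finally, let $\sigma=1$. By Lemma \ref{equi}, the difference quotients $\delta^{-1}(u(t,\cdot+\delta)-u(t))$ converge to $\partial_xu(t)$ in $L^2$ as $\delta\to0$, uniformly in $t$. The same is true for $r$, because
\[
\sum_j\|Q_{c_j}''\|_{L^2}\le C\sum_j\ka_j^{7/2}<\infty.
\]
So the $H^1$ statements follow from the $L^2$ statements with $\la+1$ in place of $\la$. Sobolev's inequality on unit intervals gives $\|r(t)\|_{L^\infty}\to0$. \qed

\section{Proof of Theorem \ref{T3}}\label{S4}

In this section subscripts denote derivatives. A direct computation gives
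\[
e_t+e_{xxx}=\tfrac12K_x,\qquad K:=3u_{xx}^2-4f'(u)u_x^2+f(u)^2.
\]
Hence, for a smooth bounded weight $\phi(t,x)$ whose derivatives have compact support in $x$,
\be\label{energy}
\frac d{dt}\int\phi\,e\,dx=-\frac12\int\phi_xK\,dx+\int(\phi_t+\phi_{xxx})\,e\,dx.
\ee
For strong solutions, \eqref{energy} is justified as usual by mollifying in $x$. Indeed, the smoothing and Strichartz estimates for the Airy group \cite{KPV} give $u_{xx}\in L^2_{loc}(\R^2)$ and $u_x\in L^3_{loc}(\R:L^3(\R))$.

\medskip
\noindent\underline{Step 1:} The sign of the energy flux.
\medskip

\begin{lem}\label{sign}
Define $\Phi\in C^1(\R^2)$ by
\[
\Phi(\alpha,\beta):=\beta\Big(3\alpha^2+\frac{33}{25}\,\alpha y-\frac{57}{35}\,y^2\Big),\qquad y:=|\beta|^{2/3}.
\]
There is $c>0$ such that, for all $(\alpha,\beta,\gamma)\in\R^3$,
\be\label{pointwise}
3\gamma^2-8\alpha\beta^2+\alpha^4+\beta\,\Phi_\alpha+\gamma\,\Phi_\beta\ge c\,(\gamma^2+y^4+\alpha^4).
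\ee
\end{lem}

\begin{proof}
We have $\beta^2=y^3$ and
\[
\beta\,\Phi_\alpha=6\alpha y^3+\tfrac{33}{25}y^4,\qquad \Phi_\beta=3\alpha^2+\tfrac{11}5\alpha y-\tfrac{19}5y^2.
\]
The left side of \eqref{pointwise} equals $3(\gamma+\frac16\Phi_\beta)^2+\frac1{12}\Pi$, where
\begin{align*}
\Pi&=12\alpha^4-24\alpha y^3+\tfrac{396}{25}y^4-\Phi_\beta^2\\
&=3\alpha^4-\tfrac{66}5\alpha^3y+\tfrac{449}{25}\alpha^2y^2-\tfrac{182}{25}\alpha y^3+\tfrac75y^4\\
&=3\big(\alpha^2-\tfrac{11}5\alpha y+\tfrac12y^2\big)^2+\tfrac1{100}\,y^2\big(44\alpha^2-68\alpha y+65y^2\big).
\end{align*}
Since $68^2<4\cdot44\cdot65$, we have $\Pi>0$ unless $\alpha=y=0$. So the left side of \eqref{pointwise} vanishes only at the origin. Both sides are homogeneous of degree $4$ when $\alpha,y$ have degree $1$ and $\gamma$ has degree $2$. The inequality follows by compactness.
\end{proof}

Put $D:=u_{xx}^2+|u_x|^{8/3}+u^4$. Given $\delta>0$, by \eqref{f} we can choose $\ve$ so that $|f'(s)-2s|\le\delta|s|$ for $|s|<\ve$. Then $K$ differs from $3u_{xx}^2-8uu_x^2+u^4$ by at most $C\delta D$. We fix $\delta$ small. Lemma \ref{sign} and Young's inequality give
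\be\label{coer}
K+\partial_x\Phi(u,u_x)\ge cD,\qquad |\Phi(u,u_x)|\le CD^{7/8},\qquad |e|\le C(u_x^2+|u|^3)\le CD^{3/4}.
\ee

\medskip
\noindent\underline{Step 2:} Almost monotonicity of the energy on the right.
\medskip

Let $\zeta\in C_c^\infty(-2,2)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Put $\omega=\zeta^8$ and $\phi(\xi)=\int_{-\infty}^\xi\omega$. Define
\[
\mathcal N_L(t,a):=\int\phi\Big(\frac{x-a}L\Big)e(t,x)\,dx.
\]
This quantity is bounded uniformly in $(L,t,a)$. From now on, constants may depend on $\sup_t\|u(t)\|_{L^2}$.

\begin{lem}\label{mono}
Let $L\ge3$, $\tau:=t_2-t_1\ge2$ and $d:=|a_2-a_1|\le\tau$. Then
\be\label{two}
\mathcal N_L(t_2,a_2)+\frac cL\int_{t_1}^{t_1+1}\!\!\int_{a_1-1}^{a_1+1}u^4\,dx\,dt\le\mathcal N_L(t_1,a_1)+C\Big(\frac1{L^2}+\frac d\tau\Big).
\ee
\end{lem}

\begin{proof}
Let $X(t)$ and $\ell(t)\ge1$ be smooth, and let $\mathcal N(t):=\mathcal N_{\ell(t)}(t,X(t))$. The weights below are evaluated at $\xi=(x-X)/\ell$. By \eqref{energy}, \eqref{coer} and an integration by parts,
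\[
\dot{\mathcal N}\le-\frac c{2\ell}\int\omega D-\frac1{2\ell^2}\int\omega'\Phi+\frac1{\ell^3}\int\omega''e-\frac1\ell\int(\dot X+\xi\dot\ell)\,\omega e.
\]
We have $|\omega'|\le C\zeta^7$ and $|\omega''|\le C\zeta^6$, and the weights are supported in an interval of length $4\ell$. By \eqref{coer} and Young's inequality, the second and third terms are at most $\frac c{8\ell}\int\omega D+C\ell^{-8}$ together.

For the last term, use $\int\omega u_x^2=-\int\omega uu_{xx}+\frac1{2\ell^2}\int\omega''u^2$ and the $L^2$ bound on $u$. They give
\[
\int\omega|e|\le C\Big(\int\omega D\Big)^{1/2}+C\ell^{-2}.
\]
Applying Young's inequality once more, we arrive at
\be\label{dN}
\dot{\mathcal N}+\frac c{4\ell}\int\omega D\le C\Big(\frac{\dot X^2+\dot\ell^2}\ell+\frac1{\ell^5}\Big).
\ee
Now let $s=(t-t_1)/\tau$, and choose
\begin{gather*}
X=a_1+(a_2-a_1)(3s^2-2s^3),\qquad \ell=\ell_1+\ell_2,\\
\ell_1=(L^3+\tau s(1-s))^{1/3},\qquad \ell_2=d\,s^2(1-s)^2.
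\end{gather*}
Then $|\dot\ell_1|\le\ell_1^{-2}$ and $\dot X^2+\dot\ell_2^{\,2}\le40\,d\,\ell_2/\tau^2$. So the right side of \eqref{dN} is at most $C(\ell_1^{-5}+d/\tau^2)$. Its integral over $[t_1,t_2]$ is at most $C(L^{-2}+d/\tau)$.

For $t_1\le t\le t_1+1$ we have $L\le\ell\le2L$ and $|X-a_1|\le3/2$, so $\omega=1$ for $|x-a_1|\le1$. Integrating \eqref{dN} gives \eqref{two}.
\end{proof}

\medskip
\noindent\underline{Step 3:} End of the proof.
\medskip

Call a sequence $(t_n,a_n)$ \emph{sublinear} if $t_n\to+\infty$ and $a_n/t_n\to0$. Let $\mathcal N_L^*$ be the supremum of $\limsup_n\mathcal N_L(t_n,a_n)$ over all sublinear sequences. In \eqref{two}, fix $(t_1,a_1)=(t,a)$ and let $(t_2,a_2)$ run through a sublinear sequence. Then $d/\tau\to0$. Hence, for every $(t,a)$,
\[
\mathcal N_L^*+\frac cL\int_t^{t+1}\!\!\int_{a-1}^{a+1}u^4\le\mathcal N_L(t,a)+\frac C{L^2}.
\]
Apply this along an arbitrary sublinear sequence. By the definition of $\mathcal N_L^*$,
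\be\label{final}
\limsup_n\int_{t_n}^{t_n+1}\!\!\int_{a_n-1}^{a_n+1}u^4\le\frac CL,\qquad \limsup_n|\mathcal N_L(t_n,a_n)-\mathcal N_L^*|\le\frac C{L^2}.
\ee
The function $u$ is uniformly continuous on $\R^2$, because $u(t)$ is bounded in $H^1$ and $u_t(t)$ is bounded in $H^{-2}$. Letting $L\to\infty$ in the first bound, we get $u(t_n,a_n)\to0$ along every sublinear sequence. That is, $\|u(t)\|_{L^\infty(I(t))}\to0$ for every $\la$ as in \eqref{la}.

Next, let
\[
\chi_t(x):=\phi\Big(\frac{x+\la(t)+2L}L\Big)-\phi\Big(\frac{x-\la(t)-2L}L\Big).
\]
This function is nonnegative, at least $2$ on $I(t)$, and supported in $|x|\le\la(t)+4L$. The second bound in \eqref{final} gives $\limsup_t\int\chi_t\,e\le CL^{-2}$. Also
\[
\int\chi_t|F(u)|\le C\|u(t)\|_{L^\infty(|x|\le\la(t)+4L)}\|u(t)\|_{L^2}^2\to0.
\]
Hence $\limsup_t\|u_x(t)\|_{L^2(I(t))}^2\le CL^{-2}$ for every $L\ge3$, which proves \eqref{pert}.

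Part (i) is immediate. Part (ii) follows from $\|u\|_{L^2(I(t))}^2\le\|u\|_{L^p}^p\|u\|_{L^\infty(I(t))}^{2-p}$. \qed

\end{document}
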